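# Conformal blocks and theta functions on singular curves

Claude

*Autonomous unpublished manuscript*

## Introduction

We identify the conformal blocks of $\mathfrak{sl}_r$ with a space of generalized theta functions on a curve with *arbitrary* singularities. Let $X$ be a connected reduced projective curve over $\mathbf C$. Remove one smooth point from each component, and let $A_X$ be the ring of functions on what remains. At each removed point place the basic representation of level $c$ of the affine algebra of $\mathfrak{sl}_r$. The space $B_c(r)$ of *conformal blocks* consists of the $\mathfrak{sl}_r(A_X)$-invariant linear forms on the tensor product of these representations.

For smooth $X$, Beauville and Laszlo [B-L] proved that $B_c(r)$ is the space of sections of $\mathcal L^c$, where $\mathcal L$ is the determinant bundle, both on the stack $\mathcal{SL}_X(r)$ of bundles with trivial determinant and on the projective moduli space. On a singular curve the first statement survives [B-F], but bundles now degenerate to sheaves which are not locally free, and $\mathcal{SL}_X(r)$ misses these limits. Descriptions by means of projective moduli spaces have been obtained for nodal curves ([B-G], [Wi]; see also [Z-Z]).

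Our description needs no hypothesis on the singularities, provided that rank and level are exchanged. Let $\mathcal C_X(c)$ be the stack of all coherent sheaves of rank $c$ on $X$ with $\chi=0$, and $\Theta$ its determinant bundle. For integral $X$, let $\mathcal U_X(c)$ be the projective moduli scheme of the semi-stable ones.

**THEOREM.** *Let $r,c\ge1$.*

a) *For every $X$, the space $B_c(r)$ is canonically dual to $H^0(\mathcal C_X(c),\Theta^r)$.*

b) *If $X$ is integral and $r$ is large enough in terms of $X$ and $c$, it is dual to $H^0(\mathcal U_X(c),\Theta^r)$.*

c) *If $X$ is integral of arithmetic genus $g$ and has planar singularities, then $B_1(r)$ is dual to $H^0(\mathcal U_X(1),\Theta^r)$ for every $r$, and has dimension $r^g$.*

Parts a) and b) hold even where the Verlinde formula fails (4.5). Part c) extends a theorem of [B-N-R] to compactified Jacobians. For smooth $X$, part a) combines [B-L] with the strange duality of Belkale [Be] and Marian–Oprea [M-O]. We use the parabolic form of that duality, due to Oudompheng [O], on the normalization of $X$.

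The new point is local. For a finite-dimensional algebra $R$, the invariants of $\mathfrak{sl}_r(R)$ in an exterior power are dual to the semi-invariants of a scheme of $R$-modules (§2). The proof follows Procesi's method for trace identities [P]. The statement is an analogue of the reciprocity for quivers of [D-W], and Cramer's rule turns out to be exactly a relation imposed by $\mathfrak{sl}_r(R)$. In §3 we pass to the fermionic Fock space, whose role in rank-level duality goes back to [N-T]. We collect in §4 what is known on the normalization, and prove a) in §5. Part b) is proved in §6. Part c) is deduced in §7 from results of Gan–Ginzburg and Haiman.

The bound on $r$ in b) is not effective, and we do not know whether it can be dropped.

## 1. The theta pairing

(1.1) The stack $\mathcal{SL}_X(r)$ is smooth and irreducible. It is the quotient of a product of affine Grassmannians by the ind-group $SL_r(A_X)$, which is integral ([B-F], §5). Given this, the argument of [B-L], §7, yields
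$$B_c(r)=H^0(\mathcal{SL}_X(r),\mathcal L^c),\qquad \mathcal L=\det R\Gamma^{-1}.$$

This space is finite-dimensional. Indeed $\mathfrak{sl}_r(A_X)$ and the regular loops span the loop algebra up to finitely many elements, which may be chosen to act locally nilpotently, and one applies the Poincaré–Birkhoff–Witt theorem. For the same reason the spaces $B_c(r)^*$ are, in a family of curves, the fibres of a coherent sheaf.

(1.2) We write $\mathcal C=\mathcal C_X(c)$. Its objects are the flat families of coherent sheaves $G$ with $\chi(G)=0$ which are locally free of rank $c$ on a dense open subset of $X$. Torsion is allowed. We put $\Theta=\det R\Gamma(G)^{-1}$.

*Lemma* 1.3. *On $\mathcal{SL}_X(r)\times\mathcal C$ there is a unique isomorphism $\det R\Gamma(E\otimes G)^{-1}\cong\mathcal L^c\boxtimes\Theta^r$ which is the obvious one for $E=\mathcal O^r$.*

Uniqueness holds over any affine scheme mapping to $\mathcal C$, because functions on the affine Grassmannians are constant. We may therefore work locally on $\mathcal C$, and uniformize $\mathcal{SL}_X(r)$ at smooth points near which $G$ is free. Modifying $\mathcal O^r$ at these points changes $\det R\Gamma(E\otimes G)$ by the $c$-th power of the change in $\det R\Gamma(E)$. This gives the isomorphism on the Grassmannians. It descends because $SL_r(A_X)$ has no characters, by the argument of [B-L], 6.6. ∎

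(1.4) The complex $R\Gamma(E\otimes G)$ has index zero, so its determinant is a section of $\mathcal L^c\boxtimes\Theta^r$. We obtain a linear map
$$\vartheta:B_c(r)^*\longrightarrow H^0(\mathcal C,\Theta^r).$$
It sends evaluation at $E$ to a section $\theta_E$, which vanishes at $G$ exactly when $H^0(E\otimes G)\neq0$. These evaluations span $B_c(r)^*$, even if $E$ is restricted to a dense open substack. The uniqueness in 1.3 gives $\theta_{E\oplus E'}=\theta_E\theta_{E'}$.

## 2. Invariants of $\mathfrak{sl}_r(R)$ in an exterior power

(2.1) In this section $R$ is a finite-dimensional commutative algebra, $P$ is a finite-dimensional $R$-module, and $M=P^*$. Let $Z$ be the affine scheme of pairs $(\rho,\varphi)$, where $\rho:R\to M_n(\mathbf C)$ is an algebra homomorphism and $\varphi:\mathbf C^n\to P$ is $R$-linear. Let $S_r(Z)$ be the space of functions on $Z$ such that
$$f(h\rho h^{-1},\varphi h^{-1})=\det(h)^{-r}f(\rho,\varphi)\qquad(h\in GL_n).$$
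The vector
$$w=\textstyle\bigwedge^{rn}(1\otimes\varphi)\in\bigwedge^{rn}(\mathbf C^r\otimes P)\otimes S_r(Z)$$
is killed by $\mathfrak{sl}_r(R)$, since this algebra acts on $\mathbf C^r\otimes\mathbf C^n$ with trace zero.

**PROPOSITION 2.2.** *For $r\ge1$, the vector $w$ puts $\bigl(\bigwedge^{rn}(\mathbf C^r\otimes P)\bigr)^{\mathfrak{sl}_r(R)}$ and $S_r(Z)$ in duality.*

We begin with the affine space $\mathbf A\supset Z$ of all pairs of $\mathbf C$-linear maps $(\rho,\varphi)$. A word $a=a_1\cdots a_k$ in elements of $R$ defines the function
$$\operatorname{tr}(a)=\operatorname{Tr}\rho(a_1)\cdots\rho(a_k).$$
A word $ma_1\cdots a_k$ with $m\in M$ defines the covector $m\varphi\rho(a_1)\cdots\rho(a_k)$. For $n$ words of this second kind, the *bracket* $[m_1,\dots,m_n]$ is the determinant of the corresponding covectors. A *monomial* is a product of $r$ brackets and of any number of traces.

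*Lemma* 2.3. *The monomials span $S_r(\mathbf A)$. Apart from multilinearity, commutativity, alternation of brackets and cyclicity of traces, their linear relations are generated by*
$$\sum_{i=0}^n(-1)^i[m_0,\dots,\widehat{m_i},\dots,m_n]\,[m_ia,m'_2,\dots,m'_n]=0,\tag{A}$$
$$\operatorname{tr}(a)\,[m_1,\dots,m_n]=\sum_{i=1}^n[m_1,\dots,m_ia,\dots,m_n],\tag{B}$$
*where $a$ may be the empty word in* (A).

By polarization it suffices to treat expressions which are multilinear in distinct matrices and covectors. Write each matrix as the tensor product of a vector and a covector. The monomials then correspond bijectively to the products of $r$ brackets of covectors and of pairings $\langle x,y\rangle$ between a covector and a vector. These products span, by the first fundamental theorem [We].

They satisfy Cramer's identities
$$\sum_i(-1)^i[x_0,\dots,\widehat{x_i},\dots,x_n][x_i,x'_2,\dots,x'_n]=0,\qquad \sum_i(-1)^i[x_0,\dots,\widehat{x_i},\dots,x_n]\langle x_i,y\rangle=0.$$
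The first is (A) with $a$ empty. In the second, follow the chain of matrices which starts at $y$. If it ends in another bracket, we get (A). If it ends at one of the $x_i$, we get (B).

It remains to show that Cramer's identities generate all relations. Let $D$ and $D'$ be the vector spaces having as bases the covector and the vector symbols. The formal products with $d$ pairings span $\operatorname{Sym}^r(\bigwedge^nD)\otimes\operatorname{Sym}^d(D\otimes D')$. This is a quotient of
$$\bigoplus_{|\lambda|=d}\textstyle(\bigwedge^nD)^{\otimes r}\otimes \mathbf S_\lambda D\otimes \mathbf S_\lambda D',$$
where $\mathbf S_\lambda$ is the Schur functor. Let $\Omega$ be the sum, over all pairs among the first $r+1$ factors, of the operator $\sum e_{ij}\otimes e_{ji}$ of $\mathfrak{gl}(D)$. Modulo Cramer's identities, $\Omega$ is the scalar $n\binom r2+rd$.

On the summand indexed by $\lambda$, the operator $2\Omega$ differs from the Casimir operator by a constant. Its largest eigenvalue is therefore attained only on the Cartan component, where
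$$\Omega=n\tbinom r2+r(\lambda_1+\dots+\lambda_n).$$
So only the Cartan components for which $\lambda$ has at most $n$ rows survive. The formal products modulo Cramer's identities thus form a quotient of
$$\bigoplus_{\lambda_{n+1}=0} \mathbf S_{\lambda+(r^n)}D\otimes \mathbf S_\lambda D'.$$
By Cauchy's formula this last space has the same dimension as the space of semi-invariants, onto which the formal products map. Hence there are no further relations. ∎

Let us prove 2.2. Let $C$ be the space of coinvariants of $\mathfrak{sl}_r(R)$ in $\bigwedge^{rn}(\mathbf C^r\otimes M)$. It is spanned by vectors of weight zero, that is, by the wedges
$$\bigwedge_{j=1}^r\,(e_j\otimes m_{j1})\wedge\dots\wedge(e_j\otimes m_{jn}).$$
The map $\Phi:C\to S_r(Z)$ defined by $w$ sends such a wedge to $\prod_j[m_{j1},\dots,m_{jn}]$. It is surjective: $S_r(\mathbf A)\to S_r(Z)$ is surjective because $GL_n$ is reductive, and (B) eliminates the traces.

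The abelian Lie algebra $\mathfrak{gl}_r(R)/\mathfrak{sl}_r(R)=R$ acts on $C$. The element $a$ acts as $E_{jj}\otimes a$, for any $j$. Define a map $\Psi$ on monomials as follows: multiply out the words in $M$ and in $R$, replace the product of brackets by the above wedge, and let each trace act through this action of $R$. The order of the brackets is immaterial, because $SL_r$ acts trivially on $C$.

Relation (B) is respected by definition. The left side of (A) is sent to the image under $E_{21}\otimes a$ of a wedge with $n+1$ factors in $e_1\otimes M$ and $n-1$ factors in $e_2\otimes M$, which is zero in $C$. By 2.3, $\Psi$ is well defined on $S_r(\mathbf A)$.

The equations of $Z$ are
$$\rho(1)-1,\qquad \rho(ab)-\rho(a)\rho(b),\qquad (ma)\varphi-m\varphi\rho(a).$$
By reductivity and the first fundamental theorem, the kernel of $S_r(\mathbf A)\to S_r(Z)$ is spanned by the monomials in which one matrix or covector has been replaced by one of these expressions. The map $\Psi$ kills them. It therefore factors through $S_r(Z)$, and $\Psi\Phi$ is the identity. ∎

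## 3. The Fock space

*Local data*

(3.1) Choose a finite set $\Sigma\subset X$ which contains the singular points and meets every component. Let $U=X\setminus\Sigma$, and let $\nu:\tilde X\to X$ be the normalization. We write $q=q_1+\dots+q_b$ for the reduced divisor over $\Sigma$.

From now on $R$ is the product of the completed local rings of $X$ along $\Sigma$. Its normalization is $\tilde R=\mathbf C[[z]]^b$, and its ring of fractions is $K=\mathbf C((z))^b$. Put $W=K^c$ and $\Lambda_N=z^N\tilde R^c$. The *Fock space* is
$$\mathbf F=\varinjlim_N\ \textstyle\bigwedge^\bullet(\mathbf C^r\otimes W/\Lambda_N),$$
where the transition map is multiplication by the standard generator of $\det(\mathbf C^r\otimes\Lambda_N/\Lambda_{N+1})$. An element of degree $k$ at stage $N$ has *charge* $k-rbcN$.

Central extensions of $SL_r(K)$ and $GL_c(K)$ act on $\mathbf F$ and commute with each other. They are split over $\tilde R$. For a representation $H$ of $\mathfrak{sl}_r(R)$ we denote by $H^R$ the subspace of invariants. All charges occurring in $\mathbf F^R$ are divisible by $r$.

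(3.2) A *local datum* over a $\mathbf C$-algebra $B$ consists of an integer $N\geq 0$, a projective $B$-module $T$ of rank $n$ on which a finite-dimensional quotient of $R$ acts, and an $R\otimes B$-linear map
$$\varphi:T\to(W/\Lambda_N)\otimes B.$$
Its *index* is $e=n-bcN$. We identify it with its pull-back along $W/\Lambda_{N+1}\to W/\Lambda_N$. It has a *Plücker vector*
$$w(T,\varphi)=\textstyle\bigwedge^{rn}(1\otimes\varphi)\in\mathbf F^R\otimes(\det T)^{-r},$$
of charge $re$.

**PROPOSITION 3.3.** *Suppose given, functorially for the local data of index $e$ over $B$-algebras, elements $f(T,\varphi)\in(\det T)^{-r}$. There is a unique linear map $\tilde f$, from the part of charge $re$ of $\mathbf F^R$ to $B$, such that $f(T,\varphi)=\tilde f(w(T,\varphi))$.*

Apply 2.2 to $P=\Lambda_{-m}/\Lambda_N$ and to a finite-dimensional quotient of $R$ which acts on $P$. The value of $f$ on the universal datum lies in $S_r(Z)\otimes B$. It is therefore given by a unique linear map on $(\bigwedge^{rn}(\mathbf C^r\otimes P))^R$. By uniqueness these maps are compatible when $m$, $N$ and the quotient of $R$ increase. Their domains exhaust the required part of $\mathbf F^R$. ∎

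*Rank-level decomposition*

(3.4) Let $\mu=(\mu_1,\dots,\mu_b)$ run through the $b$-tuples of Young diagrams with fewer than $r$ rows and at most $c$ columns. Let $v_\mu\in\mathbf F$ be the wedge, at stage $N=0$, of the vectors $z^{-1}e_i\otimes e_k$ on the $j$-th branch, for all $j$ and all $(i,k)\in\mu_j$. We use the following result ([Has]; see also [N-T]).

*The vector $v_\mu$ is a highest weight vector for both loop groups. Under the affine algebra of $\mathfrak{sl}_r(K)$ it generates the irreducible module $H_\mu$ of level $c$ and weight $\mu$. One has*
$$\mathbf F=\bigoplus_\mu H_\mu\otimes H'_\mu,$$
*where $H'_\mu$ is generated from its highest weight vector by the Lie algebra $\mathfrak{gl}_c(K)$ and the group $GL_c(K)$.*

The group is needed only to shift the charges. It follows that $\mathbf F^R$ is generated in the same way by the subspaces $H_\mu^R$.

## 4. Theta functions on the normalization

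(4.1) Consider pairs $(F,\sigma)$, where $F$ is a vector bundle of rank $c$ on $\tilde X$ and $\sigma$ is a trivialization of $F$ over $\operatorname{Spec}\tilde R$. Let $\mathbf T$ be the space of those sections of $\det R\Gamma(F)^{-r}$ on the stack of such pairs which depend on a finite jet of $\sigma$. The central extension of $GL_c(K)$ acts on $\mathbf T$ by regluing.

Define $\pi:\mathbf F\to\mathbf T$ as follows. Vectors $\xi_1,\dots,\xi_k$ of $\mathbf C^r\otimes W/\Lambda_N$ give a complex
$$H^0(U,F)^r\oplus\mathbf C^k\longrightarrow\mathbf C^r\otimes W/\Lambda_N.$$
Then $\pi(\xi_1\wedge\dots\wedge\xi_k)$ is its determinant where its index is zero, and is $0$ elsewhere. The map $\pi$ is equivariant for $GL_c(K)$ and invariant under $\Gamma=SL_r(\mathcal O(U))$.

Let $\mathbf T_\mu\subset\mathbf T$ be the subspace on which the Iwahori subgroup of $GL_c(\tilde R)$ acts by the character through which it acts on $v_\mu$. Thus $\pi(H_\mu)\subset\mathbf T_\mu$.

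(4.2) Every point of $\mathcal{SL}_X(r)$ is a bundle $E_\gamma$, glued from the trivial bundles on $U$ and on $\operatorname{Spec}R$ by some $\gamma\in SL_r(K)$. The matrix coefficients $\gamma\mapsto\psi(\gamma\xi)$ give an isomorphism
$$\bigoplus_\mu H_\mu^R\otimes(H_\mu^*)^\Gamma\ \xrightarrow{\sim}\ H^0(\mathcal{SL}_X(r),\mathcal L^c).$$

To see this, consider the $SL_r$-bundles on $\tilde X$ trivialized over $\tilde R$. Their stack is an $SL_r(R)$-torsor over $\mathcal{SL}_X(r)$. The sections of $\mathcal L^c$ on it which depend on a finite jet form the module $\bigoplus H_\mu\otimes(H^*_\mu)^\Gamma$, by [Te]. In fact they form an integrable module, which is completely reducible by [K], 10.7. Its highest weight vectors of weight $\mu$ are the parabolic theta functions, and these are identified with $(H_\mu^*)^\Gamma$ in [L-S]. It remains to take invariants under the connected group $SL_r(R)$.

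(4.3) Here is the duality theorem for smooth curves ([O], extending [Be] and [M-O]). Let $E$ be an $SL_r$-bundle and $F$ a bundle of rank $c$ on a smooth connected curve, with full flags $E_\bullet$ and $F_\bullet$ at the points $q_j$. Assume that $r\chi(F)+\sum|\mu_j|=0$. Let $E\otimes_\mu F$ be the subsheaf of $(E\otimes F)(q)$ whose polar part at $q_j$ lies in $\sum_{(i,k)\in\mu_j}E_i\otimes F_k$. The determinant of $R\Gamma(E\otimes_\mu F)$ is a section of an external product of line bundles on the two parabolic stacks. *It puts the spaces of sections of these two line bundles in duality.*

The two spaces are $(H_\mu^*)^\Gamma$ and $\mathbf T_\mu$, and the determinant is $\pi(\gamma v_\mu)$. If $r$ does not divide $\sum|\mu_j|$, both spaces vanish, because of the scalar automorphisms. Applying this to each component of $\tilde X$, we find that ${}^t\pi:\mathbf T_\mu^*\to(H_\mu^*)^\Gamma$ is bijective. Together with (4.2) this gives:

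**PROPOSITION 4.4.** *There is an isomorphism*
$$B_c(r)^*\cong\bigoplus_\mu\operatorname{Hom}(H_\mu^R,\mathbf T_\mu)$$
*which sends evaluation at $E_\gamma$ to the map $\xi\mapsto\pi(\gamma\xi)$.* ∎

*Example* 4.5. Suppose that $X$ is integral and that its only singularity is the union of the three axes in $\mathbf C^3$. Then $\dim H_\mu^R$ is a classical tensor product multiplicity, where the Verlinde formula would have a fusion coefficient. For $r=c=2$ and three adjoint representations, these numbers are $1$ and $0$. If $\tilde X$ has positive genus, (4.2) shows that $\dim B_2(2)$ exceeds the Verlinde number.

## 5. Theta functions on the stack of coherent sheaves

(5.1) Take a pair $(F,\sigma)$ and a local datum $(T,\varphi)$ of index $-\chi(F)$, over the same base. They glue to the sheaf
$$G=\operatorname{Ker}\bigl(\nu_*F(\infty\cdot q)\oplus T\longrightarrow W/\Lambda_N\bigr).$$
This is an extension of $T$ by $\nu_*F(-Nq)$. It is therefore a flat family in $\mathcal C$, and
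$$\Theta(G)=\det R\Gamma(F)^{-1}\otimes(\det T)^{-1}.$$
Let $s\in H^0(\mathcal C,\Theta^r)$. By 3.3 there is a unique linear map $\tilde s:\mathbf F^R\to\mathbf T$ such that
$$s(G)=\tilde s\bigl(w(T,\varphi)\bigr)(F,\sigma).$$
Here the image of a vector of charge $re$ is taken to be zero where $\chi(F)\ne-e$.

*Lemma* 5.2. a) *The map $\tilde s$ commutes with the central extensions of $GL_c(K)$ and of its Lie algebra.*

b) *For $s=\theta_{E_\gamma}$ one has $\tilde s(\xi)=\pi(\gamma\xi)$.*

c) *One has $\tilde s=0$ if and only if $s$ vanishes on every Artinian family of sheaves which is locally free on $U$.*

Let $h\in GL_c(K\otimes B)$, with $B=\mathbf C$ or $\mathbf C[\varepsilon]$. Regluing $F$ by $h$ gives the same sheaf $G$ as applying $h$ to the local datum, after increasing $N$. A generator of the relative determinant line of $h\Lambda_0$ and $\Lambda_0$ lifts $h$ to $\det R\Gamma(F)$, to $\det T$ and to $\mathbf F$, compatibly with $w$. Assertion a) now follows from the uniqueness in 3.3.

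The sheaf $E_\gamma\otimes G$ is glued from $F^r$ and the transform by $\gamma$ of $(\mathbf C^r\otimes T,1\otimes\varphi)$. The determinant of its cohomology is thus $\pi(\gamma\,w(T,\varphi))$. The identification of line bundles implicit here is invariant under $\Gamma$ and $SL_r(R)$, since these groups have no characters. It is therefore that of 1.3, and b) follows.

In c), the condition is sufficient because all the glued families are locally free on $U$. For the converse we show that any family $G$ over an Artinian ring $B$ which is locally free on $U$ is obtained by gluing.

Let $\hat G$ be its completion along $\Sigma$. A basis of $\hat G\otimes_RK$ determines a pair $(F,\sigma)$ with $F=G$ on $U$. Since $\Lambda_0$ is a finitely presented $R$-module, the inclusion $\Lambda_N\otimes B\to\hat G\otimes_RK$ lifts to $\hat G$ for $N$ large. The lift stays injective modulo the maximal ideal of $B$, so its cokernel $T$ is finite and flat over $B$. With the induced map $\varphi:T\to(W/\Lambda_N)\otimes B$, it is the required local datum. ∎

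**THEOREM 5.3.** *The map $\vartheta:B_c(r)^*\to H^0(\mathcal C_X(c),\Theta^r)$ is an isomorphism.*

By 5.2 a), $\tilde s$ maps $H_\mu^R$ into $\mathbf T_\mu$. By 4.4 these restrictions define an element $\kappa_\Sigma(s)$ of $B_c(r)^*$. By 5.2 b), the composite $\kappa_\Sigma\vartheta$ fixes every evaluation, so it is the identity. Hence $\vartheta$ is injective.

Suppose that $\kappa_\Sigma(s)=0$. The kernel of $\tilde s$ contains the $H_\mu^R$, and it is stable under $GL_c(K)$ and its Lie algebra. Then $\tilde s=0$, by (3.4). For arbitrary $s$, we conclude from 5.2 c) that $s-\vartheta\kappa_\Sigma(s)$ vanishes on all Artinian families which are locally free outside $\Sigma$.

If $\Sigma'\supset\Sigma$, then $s-\vartheta\kappa_{\Sigma'}(s)$ also vanishes on these families. Applying $\kappa_\Sigma$ gives $\kappa_\Sigma(s)=\kappa_{\Sigma'}(s)$. So $\kappa(s)$ does not depend on $\Sigma$. Since every sheaf in $\mathcal C$ is locally free outside some $\Sigma$, the section $s-\vartheta\kappa(s)$ vanishes on all Artinian families. As $\mathcal C$ is locally of finite type, it is zero. ∎

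*Remark* 5.4. Let $p$ be a smooth point, and $\mathcal C_p\subset\mathcal C$ the open substack of sheaves which are locally free at $p$. Using only the sets $\Sigma$ which avoid $p$, the same proof gives $B_c(r)^*\cong H^0(\mathcal C_p,\Theta^r)$.

## 6. Passing to the moduli scheme

(6.1) Now let $X$ be integral, so that $A_X=\mathcal O(X\setminus p)$. The moduli scheme $\mathcal U=\mathcal U_X(c)$ is projective, and $\Theta$ descends to an ample line bundle on it; a power of $\Theta$ is the polarization used in [Si].

A sheaf $G$ is semi-stable if and only if $H^*(E\otimes G)=0$ for some nonzero vector bundle $E$ [E]. We may assume that $\det E$ is trivial, on replacing $E$ by a sum of two general twists of $E$ with trivial total determinant. The affine open sets $\mathcal U_E=\{\theta_E\ne0\}$ therefore cover $\mathcal U$. Put
$$\mathcal V=\mathbf C\oplus\bigoplus_{r\ge1}H^0(\mathcal C,\Theta^r).$$
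By 5.3 the ideal $\mathcal V_+$ is spanned by the $\theta_E$.

*Lemma* 6.2. *The map $\mathcal V[\theta_E^{-1}]\to\bigoplus_{k\in\mathbf Z}H^0(\mathcal U_E,\Theta^k)$ is bijective.*

Let $\mathbf F_1$ be the part of charge zero of the Fock space of $\mathbf C((z))^c$, where $z$ is a coordinate at $p$. For a family $G$ in $\mathcal C_p$ with a formal trivialization at $p$, the construction of (4.1) maps $\operatorname{Sym}^k\mathbf F_1$ to sections of $\Theta^k$. Since $E$ is a modification of $\mathcal O^r$ at $p$, the section $\theta_E$ comes from a $GL_c(\mathbf C[[z]])$-invariant polynomial $P_E$.

This map kills the Plücker relations, because the sections coming from $\mathbf F_1$ are locally maximal minors. It also kills the quadrics which express invariance under $E_{21}\otimes a\in\mathfrak{sl}_2(A_X)$, for $a\in A_X$. Let $\mathcal R$ be the quotient of $\operatorname{Sym}\mathbf F_1$ by these two sets of relations.

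The Plücker relations define the Sato Grassmannian. On it, the quadrics say that the universal subspace $L\subset\mathbf C((z))^c$ satisfies $aL\subset L$ for all $a\in A_X$. By the Krichever correspondence in families [Q], $\operatorname{Proj}\mathcal R$ is thus the scheme of torsion-free sheaves in $\mathcal C$ with a formal trivialization at $p$. The sheaf is recovered from $L$ filtered by the order of poles.

Suppose that a homogeneous $s\in\mathcal V$ vanishes on $\mathcal U_E$. It comes from an element of $\mathcal R$ which vanishes on the open set $P_E\ne0$ of $\operatorname{Proj}\mathcal R$, and which is therefore killed by a power $P_E^l$. So $\theta_E^ls$ vanishes on $\mathcal C_p$, hence everywhere by 5.4. This proves injectivity.

A section over $\mathcal U_E$ pulls back to a fraction $u/P_E^l$, with $u\in\mathcal R$ of positive degree. The differences $hu-u$, for $h\in GL_c(\mathbf C[[z]])$, span a finite-dimensional space, and they vanish where $P_E\ne0$. After increasing $l$ we may thus assume that $u$ is invariant. It then descends to $\mathcal C_p$, and extends to $\mathcal C$ by 5.4. ∎

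*Lemma* 6.3. *The algebra $\mathcal V$ is finitely generated.*

We use Kronecker modules, as in [A-K]. Fix $m\geq 2g$ so large that $H^0(\mathcal O(mp))$ contains functions $h_1,h_2,h_3$ whose pole orders differ pairwise by more than $2g$. Let $r\ge2$. The maps
$$\alpha:\mathcal O(-2mp)^r\longrightarrow\mathcal O(-mp)^{2r}$$
which are injective at every point form an open subset $Y$ of a vector space, with complement of codimension at least $2$. Their cokernels define a morphism $Y\to\mathcal{SL}_X(r)$.

This morphism is dominant. Indeed, by Serre duality the cokernel of its tangent map into $\operatorname{Ext}^1(E,E)$ is dual to the space of pairs
$$(u,v)\in(M_{2r}(\mathbf C)\oplus M_r(\mathbf C))\otimes H^0(\omega_X)\quad\text{with}\quad u\alpha=\alpha v.$$
Choose generators $x,y$ of the algebra $M_r(\mathbf C)$, and take
$$\alpha=h_1\binom10+h_2\binom01+h_3\binom xy.$$
The spaces $h_iH^0(\omega_X)$ are in direct sum, so only the scalar pairs remain. The same then holds for general $\alpha$. The image of the tangent map thus has codimension $g$, and is the whole tangent space to $\mathcal{SL}_X(r)$.

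Consequently $B_c(r)$ embeds in the space of polynomials in $\alpha$ which are invariant under $SL_r\times SL_{2r}$. These polynomials are homogeneous of degree $2rcm$, as one sees by letting the scalars $(\lambda^2,\lambda)$ act on the two terms.

Let $\alpha_i$ be the coefficients of $\alpha$ in a basis of $H^0(\mathcal O(mp))$. By [D-W] and [S-V], the invariants of degree $2rcm$ are spanned by the functions
$$d(\alpha,\beta)=\det\Bigl(\sum\alpha_i\otimes\beta_i\Bigr),\qquad \beta_i\in\operatorname{Hom}(\mathbf C^{2cm},\mathbf C^{cm}).$$
Symmetrically, the functions $d(\alpha,\cdot)$ span the space $I_r$ of $SL_{2cm}\times SL_{cm}$-invariants of degree $2rcm$ in $\beta$.

A linear relation among the $d(\alpha,\cdot)$ therefore implies the same relation among the evaluations at the $\alpha$ in $B_c(r)^*$. We get a surjection $I_r\to\mathcal V_r$, sending $d(\alpha,\cdot)$ to $\theta_{\operatorname{Coker}\alpha}$. It respects products, which correspond to direct sums of maps $\alpha$. The algebra $\mathbf C\oplus\bigoplus_{r\ge2}I_r$ is finitely generated, and $\mathcal V_1$ is one-dimensional. ∎

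**THEOREM 6.4.** *One has $\mathcal U_X(c)=\operatorname{Proj}\mathcal V$. For $r$ large, $B_c(r)^*\to H^0(\mathcal U_X(c),\Theta^r)$ is an isomorphism.*

The first assertion follows from 6.2. Choose finitely many $\theta_E$ which generate $\mathcal V_+$, and apply 6.2 to them and to their products. This identifies the kernel and the cokernel of $\mathcal V\to\bigoplus_rH^0(\mathcal U,\Theta^r)$ with the local cohomology modules $H^0_{\mathcal V_+}(\mathcal V)$ and $H^1_{\mathcal V_+}(\mathcal V)$. By 6.3 these vanish in large degree. ∎

## 7. Planar singularities

*Commuting matrices*

(7.1) Let $C\subset\mathbf C^2$ be a reduced curve with equation $f=0$. Let $Z_C$ be the scheme of triples $(x,y,v)$, where $x,y$ are commuting $n\times n$ matrices with $f(x,y)=0$ and $v\in\mathbf C^n$. Define $Z_{\mathbf C^2}$ by omitting the equation $f=0$.

Brackets are now determinants of $n$ vectors of the form $a(x,y)v$, and $S_r$ denotes the semi-invariants having the weight of a product of $r$ brackets. The quotient by $GL_n$ of the locus where $v$ is cyclic is the Hilbert scheme of $n$ points.

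*Lemma* 7.2. *For $r\ge1$ the restriction $S_r(Z_C)\to H^0(\operatorname{Hilb}^nC,\mathcal O(r))$ is injective.*

Consider first $\mathbf C^2$ in place of $C$. The scheme of quadruples $(x,y,v,j)$, with $j$ a covector and $[x,y]+vj=0$, is reduced, and $j=0$ wherever $v$ is cyclic [G-G]. An element of $S_r(Z_{\mathbf C^2})$ lifts to a semi-invariant of this scheme. The lift lies in the ideal generated by the brackets, so it vanishes where $v$ is not cyclic. If it also vanishes on the Hilbert scheme, it is zero.

Let $\mathcal B$ be the tautological bundle on $\operatorname{Hilb}^n\mathbf C^2$, so that $\mathcal O(1)=\det\mathcal B$. By Haiman's theorem ([Hai], 2.1), $\mathcal B^{\otimes l}$ has no higher cohomology, and its sections are generated by $\mathbf C[x,y]^{\otimes l}$ over the ring of symmetric functions.

The scheme $\operatorname{Hilb}^nC$ is the zero locus of the section $f$ of $\mathcal B$, and this section is regular [A-I-K]. After twisting by $\mathcal O(r)$, the terms of its Koszul complex are the bundles $\bigwedge^{n-k}\mathcal B\otimes\mathcal O(r-1)$. These are direct summands of tensor powers of $\mathcal B$.

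A section of $\mathcal O(r)$ which vanishes on $\operatorname{Hilb}^nC$ therefore comes from $H^0(\bigwedge^{n-1}\mathcal B\otimes\mathcal O(r-1))$. It is thus a combination, with invariant coefficients, of products of $r$ brackets one of which has the entry $f(x,y)v$. By the first paragraph this identity holds in $S_r(Z_{\mathbf C^2})$. Such products vanish on $Z_C$. Since $S_r(Z_{\mathbf C^2})\to S_r(Z_C)$ is surjective, the lemma follows. ∎

*The compactified Jacobian*

**THEOREM 7.3.** *Let $X$ be integral, of arithmetic genus $g$, with planar singularities, and let $\bar J=\mathcal U_X(1)$. For every $r\ge1$ the map $B_1(r)^*\to H^0(\bar J,\Theta^r)$ is an isomorphism, and both spaces have dimension $r^g$.*

Let $s$ be a section of $\Theta^r$ on $\mathcal C_X(1)$ which vanishes on the torsion-free locus, and let $G$ be any point of this stack. Choose a line bundle $L$ with $H^1(G\otimes L^{-1})=0$, and an injection $L\to G$. Its cokernel $T$ has finite length $n$. At this point the stack of extensions of sheaves of length $n$ by $L$ is smooth over $\mathcal C_X(1)$.

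A general projection identifies a neighbourhood $X'$ of the support of $T$ with an open subset of a plane curve $C$. We may assume that $L$ and $\omega_X$ are trivial on $X'$. By duality, an extension of $T$ by $L$ is then a vector $v\in T^*$, and it is torsion-free exactly when $v$ generates $T^*$.

The stack of extensions with $T$ supported in $X'$ is therefore the part of $[Z_C/GL_n]$ lying over the open subset $\operatorname{Sym}^nX'$ of $\operatorname{Sym}^nC$. On it, $\Theta$ becomes $\det T^*$. Localizing 7.2 over $\operatorname{Sym}^nC$, we see that $s$ vanishes on this stack. By smoothness, $s$ vanishes near $G$. In view of 5.3, the map in the theorem is injective.

It remains to compare dimensions. Embed $X$ in a family which is versal for its singularities. The general fibre is smooth, and there $B_1(r)$ has dimension $r^g$ ([B-L], [B-N-R]). By the semi-continuity in (1.1), $\dim B_1(r)\ge r^g$ on $X$.

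The relative compactified Jacobian of this family is flat with integral fibres [A-I-K], and its total space is smooth [F-G-S]. Its canonical bundle is trivial on the generic fibre, hence comes from the base. The relative Kodaira vanishing theorem shows that $\Theta^r$ has no higher direct images. So $h^0(\Theta^r)$ is constant in the family, and equal to $r^g$. The injective map is therefore bijective. ∎
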